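\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{qst}[Thm]{Question}
\newtheorem{cnv}[Thm]{Convention}
\newtheorem{ntn}[Thm]{Notation}
\newtheorem{exa}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rp}{\mathbb{R}_{>0}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\IIo}{\mathrm{II}_1}
\newcommand{\act}{\curvearrowright}
\newcommand{\ph}{\varphi}
\newcommand{\cP}{\mathcal{P}}

\title[Wreath products over free groups]{An isomorphism theorem for wreath
products over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L36, 46L55, 37A20}

\begin{document}

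\begin{abstract}
Let $P$ be a nonabelian tracial von Neumann algebra with separable predual.
For $2 \le n \le \infty$, let $P \wr F_n$ be the crossed product of
$P^{\otimes F_n}$ by the Bernoulli action of the free group $F_n$.
Then the full $\IIo$ factor $P \wr F_n$ has fundamental group $\Rp$.
If $P$ is amenable and is not a factor, then $P \wr F_m \cong P \wr F_n$
for all finite $m, n \ge 2$.

Popa and Vaes proved that the rank is an invariant for nontrivial abelian
bases, and Vaes and Verraedt proved this for nontrivial amenable factors.
We complete the classification of the factors $P \wr F_n$, and of their
amplifications, for all amenable $P \neq \C$.

In particular, the group factors $L(S_3 \wr F_2)$ and $L(S_3 \wr F_3)$
are isomorphic.
\end{abstract}

\maketitle

\section{Introduction}\label{S_Intro}

We classify the $\IIo$ factors arising from Bernoulli actions of free groups
with amenable base.
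This settles, for all nontrivial amenable lamp groups $H$, what Popa and
Vaes~\cite{PV} call the wreath product version of the free group factor
problem: does $L(H \wr F_n)$ determine~$n$?
The answer was known to be yes when $H$ is abelian, and when $H$ is icc.
We show that it is no in every other case, and that all finite ranks then
give the same factor.
With $S_3$ the symmetric group on three letters, the smallest instance is
\[
 L(S_3 \wr F_2) \cong L(S_3 \wr F_3).
\]
The main step does not need amenability.
For every nonabelian countable group $H$, we prove that $L(H \wr F_n)$ is
isomorphic to each of its amplifications.
These factors are full, so none of them is McDuff.

Given a tracial von Neumann algebra $P$ and a countable group $\Gamma$, write
\[
 P \wr \Gamma = P^{\otimes \Gamma} \rtimes \Gamma
\]
for the crossed product by the action which permutes the tensor factors.
Thus $L(H \wr \Gamma) = L(H) \wr \Gamma$.
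Noncommutative actions of this kind were used by Connes~\cite{Co74} to
construct full factors of type~III.
The case $P = \C$ is the free group factor problem itself, whose solution
appears in the recent preprint~\cite{OAI}.
We use neither that result nor its method.

Two earlier theorems are the closest to ours.
For abelian $P \ne \C$, Popa and Vaes \cite[Theorem~1.5]{PV} combined their
uniqueness theorem for Cartan subalgebras with work of Gaboriau~\cite{Gab}
and Bowen~\cite{Bow1,Bow2}.
They showed that $(n-1)/t$ is a complete invariant of the amplification
$(P \wr F_n)^t$.
In particular, the fundamental group is trivial when $n$ is finite.
For an amenable factor $P \neq \C$, Vaes and Verraedt \cite[Theorem~A]{VV}
showed that $n$ is a complete invariant of $P \wr F_n$.
Their theorem also covers almost periodic states.
Neither theorem applies to $P = L(H)$ when $H$ is a nonabelian finite group
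or a nonabelian finitely generated nilpotent group.
As far as we know, the isomorphism problem was open for such bases, and the
fundamental group of $P \wr F_n$ had not been computed for nonabelian~$P$.

For amenable $P, Q \neq \C$, we prove that
\[
 (P \wr F_m)^s \cong (Q \wr F_n)^t
\]
in exactly the following three situations.
\begin{enumerate}
\item
$P$ and $Q$ are abelian, and $(m-1)/s = (n-1)/t$.
\item
$P$ and $Q$ are factors, and $m = n$.
\item
Neither algebra is abelian, neither is a factor, and $m$ and $n$ are both
finite or both infinite.
\end{enumerate}
The classification within the first case is the theorem of Popa and Vaes.
Within the second, the new point is that $s$ and $t$ play no role.
The third case is new.

The hypothesis on the acting group matters.
For groups having an infinite normal subgroup with relative property~(T),
Popa~\cite{PoBern} showed that the fundamental group of a Connes--St{\o}rmer
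Bernoulli action is the countable group generated by the ratios of its
weights.
For free groups we obtain $\Rp$, whatever the weights are.
See Example~\ref{E_CS}.

The proof compares two ways of cutting down by a projection of trace $1/k$.
Suppose that the base is $A \otimes R$, with $A \neq \C$ abelian and $R$ the
hyperfinite $\IIo$ factor.
If the projection is taken in $A^{\otimes F_2}$, then Bowen's stable orbit
equivalence turns $F_2$ into $F_{k+1}$.
We show that if it is taken in $R^{\otimes F_2}$, then nothing changes.
Since the two projections are equivalent, the rank is lost.

The second of these computations takes place on the Cayley tree.
Once an origin is chosen, every other vertex is matched with the edge leading
from it towards the origin, and moving the origin changes only finitely many
pairs.
This observation is familiar from the work of Julg and Valette~\cite{JV}.
We use it to move an infinite family of projections from the edges to the
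vertices, which leaves one projection unaccounted for.

To handle a general nonabelian base, we show that
$P \wr F_n \cong (P \otimes R) \wr F_n$.
Over $\Z$, the corresponding absorption holds up to an inner automorphism,
by a variant of an argument of Connes~\cite{Co75}.
That inner automorphism can then be applied to one free generator while the
others are left alone.
This co-induction step is due to Bowen~\cite{Bow1} for measure spaces and to
Vaes and Verraedt~\cite{VV} for factors.
Related absorption theorems for orbit equivalence of wreath product groups
were proved by Tucker-Drob and Wr\'obel~\cite{TDW}.

Section~\ref{S_Prelim} collects the facts we need about cocycle
perturbations, stable orbit equivalence, and intertwining.
Section~\ref{S_Main} states and proves the main theorems and derives their
consequences for groups.
Section~\ref{S_Open} shows why several hypotheses are needed and lists some
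questions.

\begin{cnv}
Von Neumann algebras have separable preduals, and states are faithful and
normal.
A tracial algebra comes with a specified tracial state.
Isomorphisms and actions preserve the specified states.
Tensor products are von Neumann algebraic and carry the product states,
and corners carry the normalized traces.
\end{cnv}

\begin{ntn}
The group $F_n$, with $2 \le n \le \infty$, is free on a set $S$, and we fix
$a \in S$.
The Bernoulli action of $\Gamma$ on $P^{\otimes \Gamma}$ is denoted by
$\sigma$; the automorphism $\sigma_g$ moves the copy of $P$ at $h$ to the
copy at $gh$.
When $\Gamma = \Z$, we also write $\sigma$ for $\sigma_1$.
The canonical unitaries in a crossed product are $u_g$.
The fundamental group of a $\IIo$ factor $M$ is
$\mathcal{F}(M) = \{ t > 0 : M^t \cong M \}$.
\end{ntn}

\section{Preliminaries}\label{S_Prelim}

We allow nontracial states at first, because this costs nothing and covers
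the Connes--St{\o}rmer actions.
The first two lemmas are standard.

\begin{Lemma}\label{L_Full}
Let $P$ be a von Neumann algebra with a state, and let $N$ be the centralizer
of the product state on $P^{\otimes F_n}$.
Then $N \rtimes F_n$ is a full $\IIo$ factor.
\end{Lemma}

\begin{proof}
Let $F_n$ act by conjugation on
\[
 L^2(N \rtimes F_n) \ominus \C 1
 = \bigl[ (L^2(N) \ominus \C 1) \otimes \ell^2(F_n) \bigr]
   \oplus \ell^2(F_n \setminus \{e\}).
\]
The first summand is contained in a multiple of the regular representation.
The second is a sum of quasiregular representations with cyclic stabilizers.
Since $F_n$ is not amenable, there are no almost invariant unit vectors.
So the center and all central sequences are trivial.
\end{proof}

\begin{Lemma}\label{L_Corner}
Let $\alpha$ be an action of $F_n$ on a tracial algebra $B$, and let
$q \in B$ be a nonzero projection.
For $s \in S$, let $w_s \in B$ satisfy $w_s^* w_s = \alpha_s(q)$ and
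$w_s w_s^* = q$.
Let $\beta$ be the action on $qBq$ determined by
$\beta_s(x) = w_s \alpha_s(x) w_s^*$.
Then
\[
 q (B \rtimes_{\alpha} F_n) q \cong qBq \rtimes_{\beta} F_n .
\]
\end{Lemma}

\begin{proof}
The elements $v_s = w_s u_s$ are unitaries in the corner.
They define a representation $g \mapsto v_g$ of $F_n$ which implements $\beta$.
We have $v_g = w_g u_g$ for some $w_g \in B$ with
$w_g^* w_g = \alpha_g(q)$ and $w_g w_g^* = q$.
Hence $\tau(x v_g) = 0$ for $x \in qBq$ and $g \neq e$.
For $b \in B$ we have $q b u_g q = (q b w_g^*) v_g$ and
$q b w_g^* \in qBq$.
So $qBq$ and the unitaries $v_g$ generate the corner.
\end{proof}

Let $\alpha$ and $\beta$ be state preserving automorphisms, possibly of
different algebras.
Write $\alpha \sim \beta$ if
$\theta \alpha \theta^{-1} = \Ad(u) \circ \beta$ for some isomorphism $\theta$
and some unitary $u$ in the centralizer.
This is an equivalence relation, and it is compatible with tensor products.
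The next lemma is the co-induction argument of~\cite{Bow1,VV}.

\begin{Lemma}\label{L_Coind}
Let $P$ and $Q$ be von Neumann algebras with states, and suppose that the
shifts on $Q^{\otimes \Z}$ and $P^{\otimes \Z}$ are equivalent under $\sim$.
Then there is a unitary $u$ in the centralizer of $P^{\otimes F_n}$ such that
the action $\alpha$ defined by
\[
 \alpha_a = \Ad(u) \circ \sigma_a
 \qquad \text{and} \qquad
 \alpha_s = \sigma_s \quad (s \in S \setminus \{a\})
\]
is conjugate to the Bernoulli action on $Q^{\otimes F_n}$.
\end{Lemma}

\begin{proof}
Set $\Lambda = \langle a \rangle$.
For a coset $c \in F_n / \Lambda$, set $B_c = P^{\otimes c}$.
By hypothesis, there are an isomorphism
$\theta \colon Q^{\otimes \Lambda} \to B_{\Lambda}$ and a unitary $u$ in the
centralizer of $B_{\Lambda}$ such that
$\theta \circ \sigma_a = \Ad(u) \circ \sigma_a \circ \theta$.
Define $\alpha$ using this $u$.
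Since $\Ad(u)$ leaves each $B_c$ globally invariant, we have
$\alpha_g(B_c) = B_{gc}$ for all $g$ and $c$.

Let $\iota \colon Q \to B_{\Lambda}$ be the restriction of $\theta$ to the
copy of $Q$ at $e$, and set $\iota_g = \alpha_g \circ \iota$.
For fixed $g$, the maps $\iota_{g a^j}$, for $j \in \Z$, are the restrictions
of $\alpha_g \circ \theta$ to the tensor factors of $Q^{\otimes \Lambda}$.
So together they identify $Q^{\otimes g \Lambda}$ with $B_{g \Lambda}$.
Taking the tensor product over all cosets gives an isomorphism
$Q^{\otimes F_n} \to P^{\otimes F_n}$ which is $\iota_g$ on the copy of $Q$
at~$g$.
It is equivariant because $\alpha_h \circ \iota_g = \iota_{hg}$.
\end{proof}

\begin{Def}
A von Neumann algebra $P$ with a state $\ph$ is \emph{admissible} if the
centralizer of $\ph \otimes \ph$ in $P \otimes P$ is not abelian.
\end{Def}

A tracial algebra is admissible exactly when it is not abelian.
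Call an element $y$ a \emph{matrix generator} if $y^2 = 0$ and
$y^* y + y y^* = 1$.
Such an element is an off-diagonal matrix unit of a unital copy of $M_2$.

\begin{Lemma}\label{L_R}
If $P$ is admissible and $J$ is countably infinite, then the centralizer of
$P^{\otimes J}$ contains a unital copy of $R$.
\end{Lemma}

\begin{proof}
Let $C$ be the centralizer of $\ph \otimes \ph$.
Choose a noncentral projection $e \in C$.
The polar decomposition of a nonzero element of $e C (1-e)$ gives a nonzero
partial isometry $v \in C$ with $v^2 = 0$.
Set $f = v^* v + v v^*$.
Then
\[
 y = \sum_{j = 0}^{\infty} (1 - f)^{\otimes j} \otimes v \otimes 1
     \otimes 1 \otimes \cdots \in C^{\otimes \N}
\]
is a matrix generator, since $(1-f)^{\otimes j} \to 0$ strongly.
Thus the centralizer of any infinite tensor power of $P$ contains a unital
copy of $M_2$.
Partition $J$ into infinitely many infinite sets and take the tensor product
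of the resulting copies.
\end{proof}

We need Connes's theorem that any two automorphisms of $R$ whose nonzero
powers are all outer are equivalent under $\sim$ \cite[Theorem~2]{Co75}.
When $P$ is a tracial factor, the next proposition can also be obtained from
the absorption theorem in the same paper.
We give a direct proof, since the case of a nontrivial center is essential
here.

\begin{Prop}\label{P_Absorb}
If $P$ is admissible, then the shifts on $P^{\otimes \Z}$ and
$(P \otimes R)^{\otimes \Z}$ are equivalent under~$\sim$.
\end{Prop}

\begin{proof}
Fix $\lambda \in \C$ with $|\lambda| = 1$ which is not a root of unity.
Choose infinite sets $J_1, J_2, \ldots \subset \Z$ such that the intervals
$[j, \, j + 4^k]$, for $k \in \N$ and $j \in J_k$, are pairwise disjoint.
Set $I_k = J_k + \{ 0, 1, \ldots, 4^k \}$.
We first construct, in the centralizer of $P^{\otimes I_k}$, a matrix generator
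$x_k$ and a unitary $w_k$ such that
\begin{equation}\label{Eq_xw}
 \sigma(x_k) \in P^{\otimes I_k}, \qquad
 w_k \sigma(x_k) w_k^* = \lambda x_k, \qquad
 \| w_k - 1 \|_2^2 \le 8 \cdot 4^{-k}.
\end{equation}

Write $L = 4^k$.
By Lemma~\ref{L_R}, the centralizer of $P^{\otimes J_k}$ contains a matrix
generator $y$ and a selfadjoint element $\xi$ which commutes with $y$ and is
uniformly distributed on $[0,1]$.
For $0 \le i \le L$, set $y_i = \sigma^i(y)$ and $\xi_i = \sigma^i(\xi)$.
Different values of $i$ use disjoint sets of tensor factors.
So the $\xi_i$ are independent random variables which commute with
$W^*(y_0, \ldots, y_L) \cong M_{2^{L+1}}$.

For $0 \le i < L$, let $e_i$ be the indicator of the event that $\xi_i$ is the
largest of $\xi_0, \ldots, \xi_{L-1}$.
For $1 \le j \le L$, set $f_j = \sigma(e_{j-1})$.
This is the indicator of the event that $\xi_j$ is the largest of
$\xi_1, \ldots, \xi_L$.
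We have $\sum_i e_i = \sum_j f_j = 1$.
Define
\[
 x_k = \sum_{i=0}^{L-1} \lambda^{-i} e_i y_i .
\]
This is a matrix generator, and
$\sigma(x_k) = \lambda \sum_{j=1}^{L} \lambda^{-j} f_j y_j$.
Any two matrix generators in a matrix algebra are unitarily equivalent.
So there are unitaries $z_{i,j} \in W^*(y_0, \ldots, y_L)$, with
$z_{i,i} = 1$, such that
$z_{i,j} (\lambda^{-j} y_j) z_{i,j}^* = \lambda^{-i} y_i$.
The unitary $w_k = \sum_{i,j} e_i f_j z_{i,j}$ satisfies
$w_k \sigma(x_k) w_k^* = \lambda x_k$.
It equals $1$ on the event that the largest of $\xi_0, \ldots, \xi_L$ is
neither $\xi_0$ nor $\xi_L$.
That event has probability $1 - 2/(L+1)$, and (\ref{Eq_xw}) follows.

By the estimate in~(\ref{Eq_xw}), the product $u = \prod_k w_k$ converges in
$\| \cdot \|_2$ to a unitary in the centralizer of $P^{\otimes \Z}$.
Since the sets $I_k$ are disjoint, $u \sigma(x_k) u^* = \lambda x_k$ for
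all~$k$.

Let $C_k$ be the relative commutant of $W^*(x_k)$ in $P^{\otimes I_k}$.
Then $P^{\otimes I_k} = W^*(x_k) \otimes C_k$.
The state is a product state for this decomposition, because $W^*(x_k)$ is a
matrix algebra in the centralizer.
Therefore $P^{\otimes \Z} = R_0 \otimes B_0$, again with a product state,
where $R_0 = \bigotimes_k W^*(x_k) \cong R$ and $B_0$ is its relative
commutant.
The automorphism $\Ad(u) \circ \sigma$ preserves $R_0$, hence also $B_0$.
So it has the form $\gamma \otimes \delta$, with
$\gamma(x_k) = \lambda x_k$.

Reindexing shows that $\gamma$ is conjugate to $\gamma \otimes \gamma$.
No nonzero power of $\gamma$ is inner, because $(x_k)$ is a central sequence
in $R_0$ and $\gamma^m(x_k) = \lambda^m x_k$.
By Connes's theorem, $\gamma \sim \rho$, where $\rho$ is the shift on
$R^{\otimes \Z}$.
Consequently
\[
 \sigma \sim \gamma \otimes \delta
 \sim \gamma \otimes \gamma \otimes \delta
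 \sim \gamma \otimes \sigma
 \sim \rho \otimes \sigma . \qedhere
\]
\end{proof}

We turn to commutative actions.
A probability space is nontrivial if it does not consist of a single atom,
and actions on probability spaces preserve the measure.
In the next theorem, the first two parts are due to Bowen~\cite{Bow1,Bow2}
(see also \cite[Theorem~A]{MRV}), and the third to Gaboriau~\cite{Gab}.

\begin{Thm}\label{T_OE}
Let $\Omega$ and $\Omega'$ be nontrivial standard probability spaces.
\begin{enumerate}
\item\label{OE_base}
For $2 \le n \le \infty$, the Bernoulli actions of $F_n$ on $\Omega^{F_n}$ and
$(\Omega')^{F_n}$ are orbit equivalent.
\item\label{OE_cut}
For $k \in \N$, the restriction of the orbit relation of
$F_2 \act \Omega^{F_2}$ to a set of measure $1/k$ is isomorphic to the orbit
relation of $F_{k+1} \act \Omega^{F_{k+1}}$.
\item\label{OE_cost}
If free ergodic actions of $F_m$ and $F_n$ are orbit equivalent, then $m = n$.
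If they are stably orbit equivalent, then $m$ and $n$ are both finite or both
infinite.
\end{enumerate}
\end{Thm}

For a free action $\Gamma \act X$ and a tracial algebra $Q$, use the diagonal
action to define
\[
 W(Q, \, \Gamma \act X)
 = \bigl( L^{\infty}(X) \otimes Q^{\otimes \Gamma} \bigr) \rtimes \Gamma .
\]
In particular,
$(L^{\infty}(\Omega) \otimes Q) \wr \Gamma
 = W(Q, \, \Gamma \act \Omega^{\Gamma})$.
A commutative relative of the following lemma is used in~\cite{MRV}.

\begin{Lemma}\label{L_W}
Let $\Gamma \act X$ be a free ergodic action of an infinite group, let
$k \in \N$, and let $U \subset X$ have measure $1/k$.
Let $\Lambda \act U$ be a free action whose orbits are the sets
$\Gamma y \cap U$.
Then
\[
 1_U \, W(Q, \, \Gamma \act X) \, 1_U
 \cong W(Q^{\otimes k}, \, \Lambda \act U).
\]
\end{Lemma}

\begin{proof}
Write the action of $\Lambda$ as $\kappa * y$, and define
$c(\kappa, y) \in \Gamma$ by $c(\kappa, y) y = \kappa * y$.
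By ergodicity, there are measurable injections
$r_1, \ldots, r_k \colon U \to X$, with $r_i(y) \in \Gamma y$, whose ranges
partition $X$ up to null sets.
For almost every $y \in U$, the formula
\[
 \pi_y(\lambda, i)^{-1} y = r_i(\lambda^{-1} * y)
\]
defines a bijection
$\pi_y \colon \Lambda \times \{1, \ldots, k\} \to \Gamma$.
The right hand side is unchanged when $(y, \lambda)$ is replaced by
$(\kappa * y, \, \kappa \lambda)$.
Hence
\begin{equation}\label{Eq_pi}
 \pi_{\kappa * y}(\kappa \lambda, i) = c(\kappa, y) \, \pi_y(\lambda, i).
\end{equation}
Permuting tensor factors by $\pi_y$ in the fiber over $y$ gives an isomorphism
\[
 \Pi \colon L^{\infty} \bigl( U, (Q^{\otimes k})^{\otimes \Lambda} \bigr)
 \to L^{\infty} \bigl( U, Q^{\otimes \Gamma} \bigr).
\]

Set $U_{\kappa, g} = \{ y \in U : c(\kappa, y) = g \}$ and
$v_{\kappa} = \sum_{g} u_g 1_{U_{\kappa, g}}$.
The $v_{\kappa}$ form a unitary representation of $\Lambda$ in the corner.
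For $f \in L^{\infty}(U, Q^{\otimes \Gamma})$ we have
\[
 (v_{\kappa} f v_{\kappa}^*)(\kappa * y) = \sigma_{c(\kappa, y)}(f(y)).
\]
By~(\ref{Eq_pi}), $\Pi$ carries the diagonal action of $\Lambda$ to
$\Ad(v_{\kappa})$.
For $\kappa \neq e$ the set $U_{\kappa, e}$ is null, so
$\tau(f v_{\kappa}) = 0$.
Finally, $1_U u_g 1_U = \sum_{\kappa} v_{\kappa} 1_{U_{\kappa, g}}$, so the
range of $\Pi$ and the $v_{\kappa}$ generate the corner.
\end{proof}

The rest of this section is used only to tell factors apart.
Let $A$ and $B$ be subalgebras of a tracial algebra $M$.
Following Popa~\cite{PoInt}, write $A \prec B$ if there are projections
$p \in A$ and $q \in B$, a normal homomorphism $\theta \colon pAp \to qBq$,
and a nonzero partial isometry $v \in pMq$ such that $xv = v \theta(x)$ for
all $x \in pAp$.
By \cite[Lemma~3.5]{Va},
\begin{equation}\label{Eq_Comm}
 A \prec B \quad \text{implies} \quad B' \cap M \prec A' \cap M .
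\end{equation}
We use the following special cases of Theorems 1.5(2), 1.10, and~1.6
of~\cite{PV}.

\begin{Thm}[Popa--Vaes]\label{T_PV}
Let $2 \le m, n \le \infty$.
\begin{enumerate}
\item\label{PV_ab}
Let $P, Q \neq \C$ be abelian tracial algebras and let $s, t > 0$.
Then $(P \wr F_m)^s \cong (Q \wr F_n)^t$ if and only if
$(m-1)/s = (n-1)/t$.
\item\label{PV_R}
If outer actions of $F_m$ and $F_n$ on $R$ have isomorphic crossed products,
then $m = n$.
\item\label{PV_int}
Let $M = B \rtimes F_n$, with $B$ tracial and amenable.
If $A \subset M$ is amenable and its normalizer generates $M$, then
$A \prec B$.
\end{enumerate}
\end{Thm}

The last lemma is a version, for centers, of Popa's conjugacy criterion for
Cartan subalgebras \cite[Theorem~A.1]{PoBetti}.

\begin{Lemma}\label{L_Centers}
For $i = 1, 2$, let $\Gamma_i$ act on a tracial algebra $B_i$, freely and
ergodically on its center $Z_i = L^{\infty}(X_i)$.
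Suppose that $M = B_1 \rtimes \Gamma_1 = B_2 \rtimes \Gamma_2$, and that
$Z_1 \prec Z_2$ and $Z_2 \prec Z_1$.
Then $\Gamma_1 \act X_1$ and $\Gamma_2 \act X_2$ are stably orbit equivalent.
\end{Lemma}

\begin{proof}
Freeness gives $Z_i' \cap M = B_i$, so $M$ is a factor by ergodicity.
Let $E$ be the projection valued measure on $X_1 \times X_2$, acting on
$L^2(M)$, such that $E(U \times V) \xi = 1_U \xi 1_V$.
Let $p_i$ be the supremum of the projections $E(C)$, over the Borel sets $C$
on which the coordinate map to $X_i$ is injective.
Each $E(C)$ commutes with the left action of $B_1$ and the right action of
$B_2$, and the family of sets $C$ is invariant under
$\Gamma_1 \times \Gamma_2$.
So $p_i$ commutes with both actions of $M$, and is therefore $0$ or $1$.

Take $\theta$ and $v$ witnessing $Z_1 \prec Z_2$.
The homomorphism $\theta$ is composition with a Borel map from a subset of
$X_2$ to $X_1$, and the spectral measure of $v$ is concentrated on the graph
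of that map.
Thus $p_2 = 1$.
Similarly, after taking adjoints, $p_1 = 1$.
It follows that $E(C) \neq 0$ for some $C$ on which both coordinate maps are
injective.
Write $C = \{ (Tx, x) : x \in V \}$ for a Borel bijection
$T \colon V \to U$.

Let $v \in M$ now be the partial isometry in the polar decomposition of a
nonzero vector in the range of $E(C)$.
Then $v = 1_U v 1_V$, and
\begin{equation}\label{Eq_v}
 f v = v (f \circ T)
\end{equation}
for all bounded Borel functions $f$ on $U$.
So $v v^* \in B_1$ and $v^* v \in B_2$.
Also, $T$ carries the measure $\tau(\, \cdot \; v^* v)$ to the measure
$\tau(\, \cdot \; v v^*)$.
After shrinking $U$ and $V$, we may therefore assume that $1_U$ and $1_V$ are
the central supports of $v v^*$ and $v^* v$, and that $T$ is a nonsingular
isomorphism.

Let $g \in \Gamma_1$, let $U_0 \subset U \cap g^{-1} U$ have positive measure,
and set $V_0 = T^{-1}(U_0)$.
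The projection $u_g 1_{U_0} v v^* u_g^*$ lies in $B_1$ and has central support
$1_{g U_0} \le 1_U$.
Hence there is $b \in B_1$ such that $y = v^* b u_g 1_{U_0} v \neq 0$.
By~(\ref{Eq_v}), for bounded Borel $f$ on $X_2$,
\[
 f y = y \, (f \circ T^{-1} g T) \, 1_{V_0} .
\]
Expand $y = \sum_{h \in \Gamma_2} u_h y_h$ with $y_h \in B_2$, and choose $h$
with $y_h \neq 0$.
Comparing coefficients shows that $T^{-1} g T = h$ almost everywhere on the
central support of $y_h$, which is a nonnull subset of $V_0$.
As $g$ and $U_0$ were arbitrary, $T^{-1}$ maps the orbit relation of
$\Gamma_1$ on $U$ into that of $\Gamma_2$.
The reverse inclusion holds by symmetry.
\end{proof}

\section{The main theorems}\label{S_Main}

We state three theorems.
The first two produce isomorphisms and do not assume amenability.
The third is the classification.

\begin{Thm}\label{T_Fund}
Let $2 \le n \le \infty$, let $P$ be admissible, and let $N$ be the
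centralizer of the product state on $P^{\otimes F_n}$.
Then
\[
 N \rtimes F_n \cong (N \otimes R^{\otimes F_n}) \rtimes F_n
 \qquad \text{and} \qquad
 \mathcal{F}(N \rtimes F_n) = \Rp .
\]
In particular, for every nonabelian tracial algebra $P$,
\[
 P \wr F_n \cong (P \otimes R) \wr F_n
 \qquad \text{and} \qquad
 \mathcal{F}(P \wr F_n) = \Rp .
\]
\end{Thm}

\begin{Thm}\label{T_Rank}
Let $A \neq \C$ be an abelian tracial algebra, let $Q$ be a nonabelian tracial
algebra, and let $k \in \N$.
Then
\[
 (A \otimes Q) \wr F_2 \cong (A \otimes Q^{\otimes k}) \wr F_{k+1} .
\]
\end{Thm}

\begin{Thm}\label{T_Class}
Let $P, Q \neq \C$ be amenable tracial algebras, let
$2 \le m, n \le \infty$, and let $s, t > 0$.
Then $(P \wr F_m)^s \cong (Q \wr F_n)^t$ if and only if one of the following
holds.
\begin{enumerate}
\item\label{C_ab}
$P$ and $Q$ are abelian, and $(m-1)/s = (n-1)/t$.
\item\label{C_fac}
$P$ and $Q$ are factors, and $m = n$.
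\item\label{C_mix}
Neither of $P$ and $Q$ is abelian or a factor, and $m$ and $n$ are both finite
or both infinite.
\end{enumerate}
\end{Thm}

The computation on the tree is the heart of the matter, so we give it first.

\begin{Prop}\label{P_Tree}
Let $t \in (0, 1]$, and let $\alpha$ be the Bernoulli action of $F_n$ on
$B = R^{\otimes F_n}$.
There are a projection $q \in B$ of trace $t$ and elements $w_s \in B$, for
$s \in S$, such that
\[
 w_s^* w_s = \alpha_s(q), \qquad w_s w_s^* = q,
\]
and the action $\beta$ on $qBq$ determined by
$\beta_s(x) = w_s \alpha_s(x) w_s^*$ is conjugate to~$\alpha$.
\end{Prop}

\begin{proof}
Let $H = F_n \times (S \cup S^{-1})$, with $F_n$ acting by left translation on
the first coordinate.
We regard $(g, s) \in H$ as the half-edge of the Cayley tree which starts at
$g$ and points towards $gs$.

Fix a projection $p \in R$ of trace $t$.
For $D \subset H$, define a $\IIo$ factor by
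\[
 B_D = \bigotimes_{h \in D} pRp \; \otimes \bigotimes_{h \in H \setminus D} R,
\]
and denote its identity by $1_D$.
Translation by $g$ gives an isomorphism $\sigma_g \colon B_D \to B_{gD}$.
Write $p_h$ for the copy of $p$ at $h$.
If $D \subset D'$ and $D' \setminus D$ is finite, we identify $B_{D'}$ with
the corner of $B_D$ determined by the projection
$1_{D'} = \prod_{h \in D' \setminus D} p_h$.

Choose $v \in R \otimes R$ with $v^* v = p \otimes 1$ and
$v v^* = 1 \otimes p$.
For distinct $h, h' \in H$, let $v_{h', h}$ be the copy of $v$ whose first leg
is at $h$ and whose second leg is at $h'$.
Set $v_{h, h} = p_h$.
In all cases, $v_{h', h}$ has initial projection $p_h$ and final
projection~$p_{h'}$.

Let $\cP$ be an invariant partition of $H$.
A \emph{transversal} for $\cP$ is a set $D$ which meets each block
$b \in \cP$ in exactly one point, denoted $D(b)$.
For such $D$, regrouping the tensor factors gives
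\[
 B_D = \bigotimes_{b \in \cP} p_{D(b)} R^{\otimes b} p_{D(b)} .
\]
So any two transversals $D$ and $D'$ determine an isomorphism
\[
 \Phi^{\cP}_{D', D}
 = \bigotimes_{b \in \cP} \Ad \bigl( v_{D'(b), D(b)} \bigr)
 \colon B_D \to B_{D'} .
\]
These maps have two properties.
First, since the same $v$ is used everywhere,
\begin{equation}\label{Eq_Equiv}
 \sigma_g \circ \Phi^{\cP}_{D', D} = \Phi^{\cP}_{gD', gD} \circ \sigma_g .
\end{equation}
Second, if $D''$ is a transversal which differs from $D'$ in only finitely
many blocks, then there is $y \in B_{D' \cap D''}$ such that
\begin{equation}\label{Eq_Local}
 y^* y = 1_{D''}, \qquad y y^* = 1_{D'}, \qquad
 \Phi^{\cP}_{D', D} = \Ad(y) \circ \Phi^{\cP}_{D'', D} .
\end{equation}
Namely, $y$ is the product of the elements
$v_{D'(b), D(b)} \, v_{D''(b), D(b)}^*$ over those finitely many blocks.

We apply this to two partitions.
The blocks of the \emph{edge partition} $\mathcal{E}$ are the pairs
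$\{ (g, s), \, (gs, s^{-1}) \}$.
The blocks of the \emph{vertex partition} $\mathcal{V}$ are the sets
$\{ g \} \times (S \cup S^{-1})$.
The sets
\[
 E = F_n \times S
 \qquad \text{and} \qquad
 V = F_n \times \{ a \}
\]
are invariant transversals for $\mathcal{E}$ and $\mathcal{V}$ respectively.
The actions of $F_n$ on $B_E$ and $B_V$ are Bernoulli actions.
Their bases are countable tensor products of copies of $R$ and $pRp$, and are
thus isomorphic to $R$.

Now let $O$ be the set of half-edges which point towards the identity:
\[
 O = \{ (g, s) \in H : |gs| < |g| \},
 \qquad
 O^+ = O \cup \{ (e, a) \} .
\]
Each edge has exactly one half in $O$, so $O$ is a transversal for
$\mathcal{E}$.
Each vertex other than $e$ has exactly one half-edge in $O$, and $e$ has none,
so $O^+$ is a transversal for $\mathcal{V}$.
For $s \in S$, the set $sO$ consists of the half-edges pointing towards~$s$.
It differs from $O$ only on the edge joining $e$ to $s$.
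Hence $O$, $sO$, $O^+$, and $sO^+$ all contain $O \cap sO$ and differ from it
by finite sets.
We view the four corresponding algebras as corners of $B_{O \cap sO}$.

Set
\[
 \Phi = \Phi^{\mathcal{E}}_{O, E} \colon B_E \to B_O
 \qquad \text{and} \qquad
 \Psi = \Phi^{\mathcal{V}}_{O^+, V} \colon B_V \to B_{O^+} .
\]
Define actions on $B_O$ and $B_{O^+}$ by
$\alpha_g = \Phi \sigma_g \Phi^{-1}$ and $\beta_g = \Psi \sigma_g \Psi^{-1}$.
Both are conjugate to the Bernoulli action with base $R$, so we may take
$(B_O, \alpha)$ to be the action in the statement.
We have $B_{O^+} = q B_O q$, where $q = p_{(e, a)}$ has trace $t$ in $B_O$.

Fix $s \in S$.
By (\ref{Eq_Local}) and~(\ref{Eq_Equiv}), there is $y_s$, with
$y_s^* y_s = 1_{sO}$ and $y_s y_s^* = 1_O$, such that
\[
 \Phi \circ \sigma_s
 = \Ad(y_s) \circ \Phi^{\mathcal{E}}_{sO, E} \circ \sigma_s
 = \Ad(y_s) \circ \sigma_s \circ \Phi .
\]
That is, $\alpha_s = \Ad(y_s) \circ \sigma_s$ on $B_O$.
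The same argument for $\mathcal{V}$ gives $z_s$, with
$z_s^* z_s = 1_{sO^+} = \sigma_s(q)$ and $z_s z_s^* = q$, such that
$\beta_s = \Ad(z_s) \circ \sigma_s$ on $B_{O^+}$.
Set $w_s = z_s y_s^*$.
Since $z_s^* z_s \le y_s^* y_s$, we get
\[
 w_s^* w_s = y_s \sigma_s(q) y_s^* = \alpha_s(q)
 \qquad \text{and} \qquad
 w_s w_s^* = q .
\]
In particular, $w_s \in B_O$.
For $x \in q B_O q$, we have
\[
 w_s \alpha_s(x) w_s^* = z_s \sigma_s(x) z_s^* = \beta_s(x). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Fund}]
By Proposition~\ref{P_Absorb} and Lemma~\ref{L_Coind}, there is a unitary
$u \in N$ such that replacing $\sigma_a$ by $\Ad(u) \circ \sigma_a$ gives an
action conjugate to the Bernoulli action with base $P \otimes R$.
The conjugacy preserves the states, so it restricts to the centralizers.
These are $N$ and $N \otimes R^{\otimes F_n}$.
Lemma~\ref{L_Corner}, with $q = 1$, now gives
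\[
 N \rtimes F_n \cong (N \otimes R^{\otimes F_n}) \rtimes F_n .
\]

Call the right hand side $M$.
It is a $\IIo$ factor by Lemma~\ref{L_Full}.
Given $t \in (0, 1]$, take $q$, $w_s$, and $\beta$ from
Proposition~\ref{P_Tree}.
Apply Lemma~\ref{L_Corner} to $1 \otimes q$ and $1 \otimes w_s$ to get
\[
 M^t \cong \bigl( N \otimes q R^{\otimes F_n} q \bigr)
   \rtimes_{\sigma \otimes \beta} F_n .
\]
Since $\beta$ is conjugate to the Bernoulli action with base $R$, this algebra
is isomorphic to $M$.
So the group $\mathcal{F}(M)$ contains $(0, 1]$ and equals $\Rp$.
When $P$ is tracial, $N = P^{\otimes F_n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Rank}]
Write $A = L^{\infty}(\Omega)$, and set
\[
 M = (A \otimes Q) \wr F_2 = W(Q, \, F_2 \act \Omega^{F_2}).
\]
Choose $U \subset \Omega^{F_2}$ of measure $1/k$.
Since $A \otimes Q$ is not abelian, Theorem~\ref{T_Fund} gives
$M \cong 1_U M 1_U$.
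By Theorem~\ref{T_OE}(\ref{OE_cut}) and Lemma~\ref{L_W},
\[
 1_U M 1_U
 \cong W \bigl( Q^{\otimes k}, \, F_{k+1} \act \Omega^{F_{k+1}} \bigr)
 = (A \otimes Q^{\otimes k}) \wr F_{k+1} . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Class}]
If both algebras are abelian, the statement is
Theorem~\ref{T_PV}(\ref{PV_ab}).
Otherwise, at least one of the two crossed products has fundamental group
$\Rp$, by Theorem~\ref{T_Fund}.
We may therefore assume that $s = t = 1$.

Suppose that $P$ is not abelian, and let $Z(P)$ be its center.
The algebra $P \otimes R$ is amenable and of type $\IIo$.
By Connes's theorem it is isomorphic to $Z(P) \otimes R$, by a map which is the
identity on the center and hence preserves the trace
(see \cite{Co76} and \cite[Chapter~XVI]{Tak}).
So Theorem~\ref{T_Fund} gives
\begin{equation}\label{Eq_Normal}
 P \wr F_m \cong (Z(P) \otimes R) \wr F_m .
\end{equation}
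The same applies to $Q$.
From now on, we replace each nonabelian base by the tensor product of its
center with $R$.

Sufficiency of~(\ref{C_fac}) is immediate from~(\ref{Eq_Normal}).
For~(\ref{C_mix}), write $Z(P) = L^{\infty}(\Omega)$, with $\Omega$
nontrivial.
Then $P \wr F_m = W(R, \, F_m \act \Omega^{F_m})$.
By Theorem~\ref{T_OE}(\ref{OE_base}) and the case $k = 1$ of Lemma~\ref{L_W},
this algebra does not depend on $\Omega$.
This settles the case $m = n = \infty$.
For finite $m$, Theorem~\ref{T_Rank} and $R^{\otimes (m-1)} \cong R$ show that
it is isomorphic to $(Z(P) \otimes R) \wr F_2$.
So~(\ref{C_mix}) is sufficient.

For the converse, suppose that
\[
 M = B_1 \rtimes F_m = B_2 \rtimes F_n,
 \qquad B_1 = P^{\otimes F_m}, \qquad B_2 = Q^{\otimes F_n} .
\]
Theorem~\ref{T_PV}(\ref{PV_int}) gives $B_1 \prec B_2$ and $B_2 \prec B_1$.
A corner of a type $\IIo$ algebra has no nonzero homomorphism to an abelian
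algebra.
Since $P$ and $Q$ are not both abelian, it follows that neither is.

Let $Z_i$ be the center of $B_i$.
If the base is a factor, then $B_i \cong R$ and the action is outer.
If it is not, then $Z_i$ is diffuse and the action on it is a nontrivial
Bernoulli action, hence free and ergodic.
In both cases $B_i' \cap M = Z_i$.
By~(\ref{Eq_Comm}), we get $Z_2 \prec Z_1$ and $Z_1 \prec Z_2$.

A diffuse abelian algebra has no nonzero normal homomorphism to $\C$.
So $P$ and $Q$ are both factors, or neither is.
In the first case, $m = n$ by Theorem~\ref{T_PV}(\ref{PV_R}).
In the second, Lemma~\ref{L_Centers} shows that the actions on the centers are
stably orbit equivalent.
By Theorem~\ref{T_OE}(\ref{OE_cost}), $m$ and $n$ are both finite or both
infinite.
\end{proof}

The algebra $L(H)$ is abelian exactly when $H$ is, and is a factor exactly
when $H$ is icc.
The theorems therefore take the following form for groups.

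\begin{Cor}\label{C_Groups}
Let $H$ be a nontrivial countable amenable group.
If $H$ is abelian or icc, then the factors $L(H \wr F_n)$, for
$2 \le n \le \infty$, are pairwise nonisomorphic.
Otherwise,
\[
 L(H \wr F_n) \cong L(S_3 \wr F_2) \not\cong L(S_3 \wr F_{\infty})
 \cong L(H \wr F_{\infty})
\]
for every finite $n \ge 2$.
\end{Cor}

\begin{proof}
Apply Theorem~\ref{T_Class} with $s = t = 1$.
\end{proof}

\begin{Cor}\label{C_Fund}
Let $H$ be any nontrivial countable group, and let $2 \le n \le \infty$.
The fundamental group of $L(H \wr F_n)$ is trivial if $H$ is abelian and $n$
is finite, and is $\Rp$ in all other cases.
\end{Cor}

\begin{proof}
Use Theorem~\ref{T_PV}(\ref{PV_ab}) for abelian $H$, and Theorem~\ref{T_Fund}
for nonabelian~$H$.
\end{proof}

\begin{Cor}\label{C_Amp}
For every $\IIo$ factor $P$ and every $t > 0$, we have
$P^t \wr F_n \cong P \wr F_n$.
\end{Cor}

\begin{proof}
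We have $P^t \otimes R \cong P \otimes R^t \cong P \otimes R$.
Apply Theorem~\ref{T_Fund} to $P$ and to~$P^t$.
\end{proof}

\begin{exa}\label{E_Nonamen}
Let $G$ be any nonabelian countable group, for instance
$\mathrm{SL}_3(\Z)$.
By Theorem~\ref{T_Rank}, for every $k \in \N$,
\[
 L \bigl( (\Z \times G) \wr F_2 \bigr)
 \cong L \bigl( (\Z \times G^k) \wr F_{k+1} \bigr).
\]
\end{exa}

\begin{exa}\label{E_CS}
Let $P \neq \C$ be a type~I factor with any state $\ph$.
Choose matrix units $e_{i,j}$ which diagonalize the density of $\ph$.
The element $e_{1,2} \otimes e_{2,1}$ centralizes $\ph \otimes \ph$ and is not
normal, so $P$ is admissible.
The action of $F_n$ on the centralizer $N$ of $P^{\otimes F_n}$ is the
Connes--St{\o}rmer Bernoulli action.
By Theorem~\ref{T_Fund}, we have $\mathcal{F}(N \rtimes F_n) = \Rp$.
The proof shows that the action is cocycle conjugate to each of its
reductions, so its fundamental group in the sense of~\cite{PoBern} is also
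$\Rp$.
\end{exa}

\section{Counterexamples and open questions}\label{S_Open}

Three examples show what cannot be improved.
The questions after them concern cases which our arguments do not reach.

\begin{exa}
Theorem~\ref{T_Fund} fails for abelian bases.
Let $A \neq \C$ be abelian and let $n$ be finite.
By Theorem~\ref{T_Class}, the factor $A \wr F_n$ has trivial fundamental group
and is not isomorphic to $(A \otimes R) \wr F_n$.
Any noncommutativity changes the outcome: the theorem applies to
$\C \oplus M_2$, however small the trace of the second summand is.
Likewise, the factor $A$ cannot be omitted from Theorem~\ref{T_Rank}, since
$R \wr F_2 \not\cong R \wr F_3$.
\end{exa}

\begin{exa}
No isomorphism $L(S_3 \wr F_2) \to L(S_3 \wr F_3)$ carries
$L(S_3)^{\otimes F_2}$ onto $L(S_3)^{\otimes F_3}$.
Such an isomorphism would identify the centers of these subalgebras.
The last paragraph of the proof of Lemma~\ref{L_Centers}, with $v = 1$, would
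then give an orbit equivalence between Bernoulli actions of $F_2$ and $F_3$.
This contradicts Theorem~\ref{T_OE}(\ref{OE_cost}).
Thus the two subalgebras intertwine into each other, by
Theorem~\ref{T_PV}(\ref{PV_int}), but are not conjugate by any automorphism.
\end{exa}

\begin{exa}
The free group cannot be replaced by an arbitrary nonamenable group.
Let $\Gamma$ be an infinite group with property~(T).
Popa~\cite{PoBern} proved that the reduction of the Bernoulli action on
$M_2^{\otimes \Gamma}$ by a nontrivial projection cannot be perturbed to an
action at all.
\end{exa}

In Popa's setting the fundamental group distinguishes many Connes--St{\o}rmer
actions.
By Example~\ref{E_CS}, it distinguishes none for free groups.

\begin{qst}
Are all Connes--St{\o}rmer Bernoulli actions of $F_n$ cocycle conjugate?
\end{qst}

Proposition~\ref{P_Tree} treats one value of $t$ at a time, and we do not know
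how to choose the resulting isomorphisms coherently.

\begin{qst}
Does $(R \wr F_n) \otimes B(\ell^2)$ admit a continuous trace scaling action
of $\Rp$?
\end{qst}

The same proposition depends on the fact that moving the origin changes only
finitely many half-edges.
We see no substitute for this in a group with one end.

\begin{qst}
What is the fundamental group of $R \wr \Gamma$ when $\Gamma$ is the
fundamental group of a closed orientable surface of genus at least two?
\end{qst}

Finally, Example~\ref{E_Nonamen} trades rank against copies of the lamp group.
We have not classified the factors with nonamenable base.

\begin{qst}
For which nonamenable countable groups $H$ are $L(H \wr F_2)$ and
$L(H \wr F_3)$ isomorphic?
\end{qst}

\end{document}
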